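# Breaking the factor 2 for Euclidean k-center in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time (2−ε)-approximation for the k-center problem in the Euclidean plane. Here ε > 0 is an absolute constant, k is part of the input, and at most k centers are used. The best previous ratio was 2, from 1985. As a consequence, a planar set accessible only through a nearest-neighbor oracle can be clustered within a factor below 2 using O(k) queries and poly(k) time.

## 1. Introduction

For P ⊂ ℝ², let opt_k(P) be the least r such that k disks of radius r, centered anywhere, cover P.

**Previous results.** Gonzalez [6] and Hochbaum and Shmoys [9] gave 2-approximations in 1985. Unless P = NP, this ratio is optimal in general metrics, and also in the plane under the ℓ₁ and ℓ∞ norms [5]. For the Euclidean plane, Feder and Greene [5] proved NP-hardness below (1+√7)/2 ≈ 1.822.

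The upper bound has not moved since. Blank et al. [2] call closing the Euclidean gap a major open problem, and Kozma [10] notes that it is unknown whether factor-2 hardness extends to the plane. Better ratios were known only with time superpolynomial in k [1], or with more than k centers [8].

Har-Peled, Kumar, Mount and Raichel [7] showed that O(k) nearest-neighbor queries extract an accurate summary of an implicitly given set. Turning that summary into k centers in polynomial time meets the same barrier.

**New results.**

**Theorem 1.** There is an absolute constant ε > 0 and a deterministic polynomial-time algorithm that, given a finite P ⊂ ℚ² and an integer k, covers P by at most k disks of radius (2−ε)·opt_k(P).

**Corollary 2.** Let P ⊂ [0,1]² be compact and accessible only by exact nearest-neighbor queries. With O(k) queries and poly(k) real-RAM time, one can find k centers that cover P with radius (2−ε/2)·opt_k(P).

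*Proof.* By [7, Theorem 3.2], O(m) queries and poly(m) time yield a set Q ⊂ P such that all of P is within opt_m(P) of Q. Take m = O(k) so that opt_m(P) ≤ (ε/2)opt_k(P), and apply Theorem 1 to Q. ∎

We make no attempt to estimate ε or the exponent of the running time. Higher dimensions, and the variant whose centers must be input points, are not settled here.

There are O(n³) candidates for the optimal radius, where n = |P|. After trying each and rescaling, Theorem 1 reduces to the following statement. Put ρ = 2−ε, and call a disk of radius ρ *big*.

**Theorem 3.** If P can be covered by k unit disks, then a cover by at most k big disks can be found in polynomial time.

**Outline.** We run a local search in which a big disk costs slightly more than a unit disk. We compare a local optimum with a better cover through the intersection graph of the two covers.

The main step (Section 3) shows that wherever this graph branches, enlarging a few unit disks saves a disk. So the graph has few branch points. It may still contain arbitrarily long paths, which swaps of bounded size cannot handle. Our moves handle them by a weighted perfect matching (Section 4). Planar separators then produce an improving move (Section 5).

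The separator analysis of local search is due to Mustafa and Ray [12] and Chan and Har-Peled [3]. By itself it loses a small fraction of k, and the work here is to remove that loss. Matching was used to beat a metric threshold for Euclidean k-supplier by Nagarajan, Schieber and Shachnai [13].

**Conventions.** Throughout, ε is a sufficiently small rational. The symbol o(1) denotes a quantity tending to 0 with ε, uniformly over all configurations, and x ≈ y means |x−y| = o(1). For a set Z, the statement Z ≈ y means that z ≈ y for all z ∈ Z. A unit disk is named by its center v, and D(v) is its set of points.

## 2. Geometry

Two unit disks whose centers are within 2−2ε lie in one big disk. A finite family of unit disks with no such pair is a *near-packing*.

Let A and B be near-packings, which we call the two *colors*. Let H be the bipartite graph joining a ∈ A to b ∈ B when their *lens* D(a)∩D(b) is nonempty. Its degrees are bounded by an absolute constant Δ.

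To *enlarge* a unit disk is to replace it by a big disk containing it. For intersecting unit disks v and u, define:

- E(v→u), the big disk centered at v + (1−ε)(u−v)/2;
- the *cap* Z(v→u) = D(u) ∖ E(v→u);
- the point π(v→u) = u + (u−v)/2.

The disk E(v→u) is an enlargement of v. When we use it, we say that v is *pushed toward* u. Its center is within ε of (u+v)/2.

**Lemma 4.**

(a) If Z(v→u) ≠ ∅, then |u−v| ≈ 2, Z(v→u) ≈ π(v→u), and D(u)∩D(v) ≈ (u+v)/2.

(b) If v and w are distinct neighbors of u in H, then both E(w→u) and E(u→w) contain every point within 1/4 of π(v→u). In particular, D(u) ⊂ E(v→u) ∪ E(w→u).

(c) Fix κ ∈ (0,1). If |x−v| ≤ 3−κ, then some enlargement of v contains every point within κ/4 of x.

*Proof.* (a) A point of the cap is within 1 of u and farther than 2−2ε from (u+v)/2, which is itself within 1 of u. So the triangle inequality is nearly tight. This gives the first two claims, and the third follows from the first.

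(b) Put u = 0. The distance from π(v→u) = −v/2 to w/2 is |v+w|/2, and

|v+w|² = 2|v|² + 2|w|² − |v−w|² ≤ 12 + o(1).

Now use √3 + 1/4 < 2.

(c) Move the center toward x by min(1−ε, |x−v|). ∎

**Lemma 5.** Suppose every neighbor of a vertex a has degree at least 3. Then the vertices at distance two from a in H can be enlarged simultaneously so that they cover all lenses of a.

*Proof.* Put a = 0, and move each such center toward 0 by 1−ε. Let x ∈ D(a)∩D(b), and let c₁, c₂ be two other neighbors of b. We claim that one of their enlargements covers x.

By compactness, it suffices to exclude the limiting configuration. In it, |x| ≤ 1, |x−b| ≤ 1, |c₁−c₂| ≥ 2, and for i = 1, 2,

|cᵢ−b| ≤ 2,  dᵢ := |cᵢ| ≥ 2,  |x − (1−1/dᵢ)cᵢ| ≥ 2.

Write rᵢ = |x−cᵢ|. The last inequality says (1−1/dᵢ)rᵢ² + |x|²/dᵢ − (dᵢ−1) ≥ 4. Hence

rᵢ² ≥ 5 + (dᵢ−1) + 3/(dᵢ−1) ≥ 5 + 2√3,

with equality only if |x| = 1 and dᵢ = 1+√3.

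The midpoint m of c₁c₂ satisfies |m−b| ≤ √3. Therefore

(r₁²+r₂²)/2 = (|c₁−b|²+|c₂−b|²)/2 + 2⟨m−b, b−x⟩ + |b−x|² ≤ 5 + 2√3.

So equality holds throughout. The points x, b, m lie in this order on the perpendicular bisector of c₁c₂, with |x−b| = 1, |b−m| = √3 and |cᵢ−b| = 2.

Since d₁ = d₂ and |x| = 1, the origin is either b or 2x−b. In the first case dᵢ = 2, and in the second dᵢ > 2+√3. Both contradict dᵢ = 1+√3. ∎

**Lemma 6.** There is an absolute κ > 0 with the following property. Let b, a, w, c be a path in H with |a−b| ≈ 2 and |c−w| ≈ 2, and let p = π(c→w). Then at least one of the following holds:

1. |p − (a+b)/2| ≤ 2−κ;
2. |p − π(b→a)| ≤ 2−κ;
3. |c − π(b→a)| ≤ 3−κ;
4. |c − π(a→b)| ≤ 3−κ.

*Proof.* Otherwise compactness gives a configuration with a = 0, b = (−2,0), |c−p| = 3 and w = (2p+c)/3, where |w| ≤ 2. In it, p = (p₁,p₂) is at distance at least 2 from both (±1,0), and c = (c₁,c₂) is at distance at least 3 from both (1,0) and (−3,0).

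Put s = |p₁|. These conditions give

|p|² ≥ 3+2s,  |c|² ≥ max(8+2c₁, −6c₁) ≥ 6,  2|p|²+|c|² = 3|w|²+6 ≤ 18.

Thus |c|² ≤ 12−4s, so s ≤ 3/2 and |c₁| ≤ 2−2s/3. It follows that p₂² ≥ 3. Since c₁ is within 2 of either 1 or −3, we also have c₂² ≥ 5.

If p₂c₂ < 0, then |p−c| ≥ √3+√5 > 3. If p₂c₂ > 0, then

|p−c|² ≤ (15−2s) + 2s(2−2s/3) − 2√15 ≤ 63/4 − 2√15 < 9.

Both contradict |p−c| = 3. ∎

## 3. Branching saves a disk

Let W ⊂ A∪B satisfy |W∩A| > |W∩B|. Think of starting from the family A, removing W∩A and inserting W∩B. The disks of the resulting family (A∖W) ∪ (W∩B) are *available*.

Enlarge some available disks. A removed disk is *safe* if all its lenses are covered by the inserted and the enlarged disks. If every removed disk is safe, we have an *A-saving*. Its *support* consists of W and the enlarged disks. A *B-saving* is defined with the colors exchanged. In either case, the removed disks are those of the majority color in W.

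A vertex of H is a *junction* if its degree is at least 3, and *plain* otherwise. The *K-neighborhood* of a vertex j consists of the vertices joined to j by a path with at most K junctions.

**Proposition 7.** There is an absolute integer K ≥ 4 with the following property. If the K-neighborhood of a junction j is not its whole component, then it contains the support of a saving with at most K enlarged disks.

*Proof.* Suppose not. Every construction below involves boundedly many junctions, enlarges boundedly many disks, and stays in a bounded neighborhood of j in the above sense. We take K larger than all these absolute bounds. Assertions about all vertices refer to that neighborhood.

**Step 1: strands.** Every vertex has a plain neighbor, since otherwise Lemma 5 gives a saving with |W| = 1. In particular, a plain vertex is adjacent to at most one junction.

For each junction v, choose two plain neighbors as its *guards*, or one if it has only one. Put Z_v = ∅ if v has two guards, and Z_v = Z(g→v) if it has a single guard g. By Lemma 4(b), pushing the guards toward v covers D(v) ∖ Z_v.

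Take a maximal matching among pairs of oppositely colored junctions u, v with Z_u ∩ Z_v ≠ ∅. Matched junctions are *partners*.

Let G ⊂ H consist of the edges between two plain vertices, between a junction and its guard, and between partners. Then G has maximum degree 2, and no vertex has two junctions as G-neighbors.

The components of G are paths and cycles, which we call *strands*. The other edges of H are *rungs*. Every junction lies on a rung, and every rung has a junction as an endpoint.

By Lemma 4(a,b), we have:

**(M)** Let v be a junction with Z_v ≠ ∅, and let w be a neighbor other than its guard. All points within o(1) of Z_v lie in each of E(v→w), E(w→v), and the big disk centered at v.

**Step 2: rules for safety.** Given W, a *standard enlargement* pushes each available guard toward its junction. It enlarges each available junction either concentrically or, where we specify this, by a push toward an adjacent junction. Pushing any available vertex toward one adjacent junction is compatible with this convention. We perform only the enlargements that are used below.

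Let x be a removed vertex.

**(R1)** *If x has two G-neighbors, both in W, then x is safe.*

This is clear if x is plain. Otherwise its guards cover D(x) ∖ Z_x, and if Z_x ≠ ∅, its partner covers Z_x by (M).

**(R2)** Let v ∉ W be a junction that is a G-neighbor of x. An *ordinary cut at v* pushes two available neighbors of v toward v. *After such a cut, (R1) applies as if v belonged to W.*

Indeed, the two pushes cover D(v). If x is the partner of v, one of the two pushed disks is not the guard of v, and it covers Z_x by (M).

**(R3)** *Let x be an end of its strand, with its guard in W if it has one. Let xu be a rung with u ∉ W. If the G-neighbors of u lie outside W and are enlarged in the standard way, then the lens of xu is covered.*

First, u is a junction. Otherwise x would be a junction with a plain neighbor that is not a guard, so x would have two guards and would not be an end.

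If x is plain, then u has two guards for the same reason, and they cover D(u). If x is a junction, only Z_x ∩ Z_u remains to be covered. If this set is nonempty, then u has a partner, because x has none and the matching is maximal. That partner covers Z_u by (M).

Together these rules give:

**(∗)** Let W be a subpath of a strand with an odd number of vertices and boundedly many junctions. Suppose every G-edge leaving W ends at an ordinary cut, and the cuts push distinct disks. Then W gives a saving.

**Step 3: a cut of the other parity.** Suppose W runs along a strand toward a junction w ∉ W. Let ℓ ∈ W be the vertex preceding w, and suppose ℓ has the majority color. Let c be an available neighbor of w.

Suppose also that w is adjacent to an earlier junction a on this stretch, and let b ∈ W be the neighbor preceding a. The picture is

…, b, a, …, ℓ, w, c,  with an extra edge aw.

We allow ba and wc to be rungs. We show that W can be ended at a, or just before b, or at ℓ, with the vertices at the new end safe. All three choices preserve the difference between the two colors in W. We call this a *special cut*.

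*Case 1: Z(b→a) is empty, or one of ℓ, c is within 3−κ/2 of π(b→a).* End W at a, and push b toward a. If a cap remains, cover it by enlarging ℓ or c using Lemma 4(c). Then D(a) is covered.

*Case 2: c is within 3−κ of π(a→b).* End W just before b. Push a toward b, and enlarge c to cover the remaining cap. Then D(b) is covered.

A G-neighbor of b that remains in W is plain or is the partner of b. It cannot be guarded by b, since a plain b has no junction neighbor other than a. If it is the partner of b, its cap is covered by (M). So it is as safe as if b were in W.

*Case 3: otherwise.* End W at ℓ. Push b toward a and c toward w.

Suppose Z(c→w) meets D(ℓ). Then p = π(c→w) is within 1+o(1) of ℓ, and Lemma 6 applies. Its alternatives 2, 3 and 4 would put us in Case 1 or Case 2. So alternative 1 holds, and E(b→a) contains all points within o(1) of p.

Whether or not Z(c→w) meets D(ℓ), the lens of ℓw is therefore covered. This suffices if ℓ is plain.

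Otherwise ℓ is the partner of w, and we must cover Z_ℓ. If c is not the guard of w, then E(c→w) does so by (M). If c is the guard, then Z(c→w) = Z_w meets Z_ℓ. Hence Z_ℓ ≈ p, and E(b→a) covers it.

**Step 4: strands have boundedly many junctions.** Let I be a subpath of a strand that avoids the ends of the strand and has 2Δ+1 junctions in its interior. We claim that I has a *chord*, meaning a rung with both endpoints in I.

Suppose not. Among these junctions, Δ+1 have the same color. Two of those have rungs to distinct vertices outside I. Let W be the odd path strictly between these two junctions. Cut at each, using its rung and its G-neighbor outside W. Then (∗) gives a saving, which proves the claim.

Now suppose a strand has at least 4Δ+20 junctions. Choose two such subpaths I₁ and I₂, from left to right, with at least two further vertices before, between and after them. Each has a chord, and the endpoints of these chords are junctions.

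Let u be the right endpoint of the chord of I₁. Cut at u, using this chord and the left neighbor of u. Start W immediately after u.

Let aw be the chord of I₂, with a on the left. There are two cases.

- If the first vertex of W has the color of a, end W by the special cut.
- Otherwise end W by an ordinary cut at a, using w and the right neighbor of a.

In both cases W is odd, and it gives a saving by (R1), (R2) and Step 3. So every strand has fewer than 4Δ+20 junctions.

**Step 5: strands are arranged in a row.** Every strand has an even number of vertices. For cycles this follows from bipartiteness, and for paths from (∗).

We claim that a strand S has at most one outside neighbor of each color.

Suppose S is a cycle with distinct outside neighbors z, z′ of one color, adjacent to v, v′ ∈ S respectively. If v = v′, cut at v using z and z′, and take W = S−v. Otherwise let W be one of the two open arcs between v and v′. Cut at v and v′ using z, z′ and their G-neighbors on the other arc. These G-neighbors are distinct, since no vertex has two junctions as G-neighbors. In both cases (∗) applies.

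Suppose S is a path. If an interior vertex v has an outside neighbor z, let W be the odd component of S−v. Cut at v using z and the G-neighbor of v outside W. If an end v has two outside neighbors, cut at v using both, and take W = S−v. Again (∗) applies. The two ends of S have different colors, so the claim follows.

Apply the claim both to S and to the strands adjacent to it. It shows that at most two edges leave S, and that if there are two, they leave from vertices of different colors.

**Step 6: conclusion.** The component extends beyond the K-neighborhood of j. By Steps 4 and 5, there are six distinct consecutive strands S₁, …, S₆ near j.

The edge between S₃ and S₄ has a junction endpoint. By symmetry, write this edge as wc, with w ∈ S₃ a junction. Let v₀v₁ be the edge from v₀ ∈ S₂ to v₁ ∈ S₃.

Follow S₃ along a path v₁, …, v_m = w. We choose the path so that, if v₁ is a junction, v₂ is a guard of v₁. Since v₁ and w have different colors, the set

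W = S₂ ∪ {v₁, …, v_{m−1}}

has an excess of one vertex of the color of v₁. If v₁ is a junction, push v₀ and v₂ toward it. Thus v₁ is safe whenever both belong to W.

The junction w has a neighbor z other than v_{m−1} and c, and z ∈ S₃ by Step 5. If z ∉ W, make an ordinary cut at w using z and c. Otherwise z = vᵢ for some i ≤ m−2, and we make the special cut with a = vᵢ and b = v_{i−1}.

The remaining removed vertices are safe by (R1), apart from a possible end of S₂. Any neighbor of that end outside W is either the fully covered vertex b of Case 2, or lies in S₁. The enlargement on S₁ is standard, so (R3) applies. We have found a saving, which is a contradiction. ∎

## 4. The algorithm

Put τ = 1/(4K). A unit disk costs 1, and a big disk costs 1+τ.

We maintain a partition of P into nonempty *cells*, each contained in a big disk. A cell costs 1 if it fits in a unit disk, and 1+τ otherwise. Any cover by unit and big disks yields a partition of no greater cost.

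### Splitting cells

Fix a small absolute rational η > 0 such that the following holds.

**(F)** If x, y, s lie in a unit disk, |x−y| ≥ 2−2η and |s−y| ≥ 1/3, then |s−x| ≤ 1.99.

Such an η exists because |s−x|² + |s−y|² ≤ 4 + O(√η). We choose ε after η.

A *tip* of a cell C is a nonempty subset Λ with three properties:

- its diameter is at most η;
- its distance from C∖Λ is at least 1/3;
- its distance from some point of C is at least 2−η.

Distinct tips are disjoint. A cell C of cost 1 is *splittable* in either of two cases.

- It has exactly one tip Λ. Its two *nodes* are Λ and C∖Λ, and its *side* is empty.
- It has exactly two tips L and R, and dist(L,R) ≥ 2−2η. Its nodes are L and R, and its side is C∖(L∪R).

### Moves

Let t ≥ 26 be an absolute constant, chosen in Section 5. A *proposal* consists of:

- a set Y of at most t cells;
- a family 𝒟 of at most t unit or big disks;
- at most t *stubs*, each the intersection of a cell of Y with a unit disk.

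We require that 𝒟 and the stubs together cover the cells of Y, and that

cost(𝒟) + (number of stubs)/2 < cost(Y).  (1)

Given a proposal, form a multigraph whose nodes are the stubs and the nodes of all splittable cells outside Y. Join the two nodes of each such cell by a *home edge* of weight 0. For every other pair of nodes X, X′, add:

- an edge, if X∪X′ fits in a unit disk;
- an edge *heavy at X*, if the cell of X has a nonempty side S, dist(X,X′) ≥ 2−2η, and X∪S∪X′ fits in a unit disk.

An end of a non-home edge that is not heavy is *light*. The weight of the edge is the sum of the contributions of its two ends. At a cell with nonempty side, a light end contributes +1/8 and a heavy end contributes −1/8. All other ends, including those at stubs, contribute 0.

The proposal *succeeds* if this graph has a perfect matching of weight at most 0.

**Lemma 8.** A successful proposal yields a partition of strictly smaller cost.

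*Proof.* Let M be the matching. By (1), it suffices to cover the stubs and the splittable cells outside Y at cost at most |M|.

Take one unit disk for each edge of M, where a home edge stands for its whole cell. The non-home edges link cells into cycles, and into paths that end at stubs.

Consider one such path or cycle. Among its cells with nonempty side, say that α have two light ends and β have two heavy ends. We call these *light cells* and *heavy cells*. The weight of the path or cycle is (α−β)/4, and only the sides of light cells can be uncovered. We use two operations.

*Repairing a light cell costs τ.* Let a be a unit disk containing the cell, and let b be the disk of either incident edge, containing a tip L. Push b toward a. By Lemma 4(a), any point of Z(b→a) has distance ≈ 2 from L. By (F), the side is within 1.99 of L. So the side is now covered.

*Merging at a heavy cell gains 1−τ.* The two incident disks both contain the side S. If their centers are within 2−2ε, one big disk contains both. Otherwise S ≈ s for any s ∈ S. By (F), all four nodes of the two edges lie within 1.99 of s. So the big disk centered at s can replace both disks.

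No edge has two heavy ends, so different merges use different disks.

On a path, or on a cycle with β ≥ 2, merge at at least β/3 of the heavy cells, no two of them consecutive among the heavy cells. A maximal run of light cells has one more incident disk than it has cells, and at most one of its two outer disks has been merged. So every light cell can be repaired with a disk of its own. The additional cost is at most

τα − (1−τ)β/3 ≤ (α−β)/4.

On a cycle with β ≤ 1 and α ≥ β, restore the home edges at no additional cost. On a cycle with β = 1 and α = 0, merge, at additional cost τ−1 ≤ −1/4.

In every case the additional cost is at most the weight, and the total weight is at most 0. ∎

**The algorithm.** Start with singleton cells, and apply successful proposals until none exists.

The cost is a multiple of τ and is initially n, so there are O(n) rounds. Disks of a fixed radius cut out O(n²) different subsets of P, which can be listed from an arrangement of circles. Each round therefore examines n^{O(t)} proposals, each by one minimum-weight perfect matching computation [4]. All geometric tests involve algebraic numbers of bounded degree. The running time is polynomial.

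## 5. Proof of Theorem 3

Suppose that k unit disks cover P, but the algorithm stops with more than k cells. For each cell, fix an enclosing disk of the same cost, and name the cell after that disk.

An *exchange* is a set A of cells together with a family B of unit and big disks covering them. Let f_A and f_B be the numbers of big disks in A and B. The *value* of the exchange is

|A| − |B| − 2τf_B.

Choose an exchange of maximum value V and, subject to that, with |B| minimum. Replacing all cells by k unit disks shows that V ≥ 1. Put N = V + f_A + f_B. Then

cost(A) − cost(B) = V + τf_A + τf_B ≥ τN.  (2)

A proposal without stubs always succeeds, using the home edges. Hence the unit disks of A form a near-packing. So do those of B, by the maximality of V.

Similarly, neither family has 26 centers in a unit square, since those disks could be replaced by 25 unit disks. So the bipartite intersection graph H⁺ of the disks of A and B has degrees bounded by an absolute constant. Let H be its subgraph induced by the unit disks.

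The constants in O(·) below do not depend on t.

### 5.1 There are O(N) junctions

Each component of H⁺ is itself an exchange. It has positive value, since otherwise we could delete it. Components without big disks have integer value, so there are at most V of them.

*Mark* one vertex in each of these components. Also mark all big disks and their neighbors. There are O(N) marks, and every component of H contains one.

Consider savings in H with unmarked support and at most K enlarged disks.

- A B-saving could be applied to B, increasing the value by at least 1−2τK = 1/2. So none exists.
- An A-saving is itself an exchange of value at least 1/2: the cells in its support are covered by its inserted and enlarged disks. Values add over disjoint supports, so at most 2V such savings have pairwise disjoint supports.

Only O(N) junctions have a mark in their K-neighborhood. By Proposition 7, the K-neighborhood of every other junction contains a saving. Each such neighborhood meets O(1) others. Hence there are O(N) junctions, and we mark them all.

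The unmarked vertices now have degree at most 2 in H⁺. They form O(N) paths, which we call *chains*.

### 5.2 The cells on chains are splittable

Let b′, a, b, a′ be consecutive vertices of a chain, with a ∈ A. Call the edge ab *rigid* if the cell a has a point in Z(b′→a) ∩ Z(a′→b), and *loose* otherwise. If ab is loose, then E(b′→a) and E(a′→b) cover all points of the cell a that lie in D(b).

Suppose two loose edges enclose a subpath W with an odd number of vertices, at least five. Remove the majority color of W, insert the other color, and make these two pushes at each end. The four pushed disks are distinct and available.

On the points of the cells, this acts exactly like a saving. So the argument of Section 5.1 shows that there are at most 2V disjoint such configurations. They are intervals of chains, so 2V further marks destroy all of them.

If a remaining chain has loose edges of both parities, then all its loose edges lie in a subpath of bounded length. Mark that subpath. Now in each chain the edges of one parity are all rigid, ignoring the two end edges. Call the edges of the other parity *links*.

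A link ab is *empty* if the cell a misses D(b). A chain has at most one empty link. Otherwise, deleting the balanced subpath between two empty links would give an exchange of the same value with smaller B. Mark an endpoint of each empty link. There are still O(N) marks.

Write a chain as …, b_{i−1}, aᵢ, bᵢ, a_{i+1}, …, where the edges aᵢbᵢ are rigid. Let Cᵢ be the cell aᵢ, and put

Λᵢ = Cᵢ ∩ D(b_{i−1}),  Qᵢ = Cᵢ ∩ D(bᵢ).

Then Cᵢ = Λᵢ ∪ Qᵢ and Λᵢ ≠ ∅.

**Lemma 9.** If aᵢ is at least three steps from the ends of its chain, then Cᵢ is splittable. One of its nodes is Λᵢ, and Qᵢ is the union of the other node and the side. If the side is nonempty, that other node is at distance at least 2−2η from Λ_{i+1}.

*Proof.* Let p ∈ Cᵢ witness that aᵢbᵢ is rigid. Put u = aᵢ−p and v = bᵢ−p. By Lemma 4(a), |u| ≈ |v| ≈ 1 and

b_{i−1} ≈ p+3u,  a_{i+1} ≈ p+3v,  Λᵢ ≈ p+2u,  Λ_{i+1} ≈ p+2v.

The disks b_{i−1} and a_{i+1} are not adjacent, so |u−v| ≥ 2/3 − o(1). This has two consequences.

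First, Qᵢ ⊂ D(aᵢ)∩D(bᵢ) has diameter at most 2√(8/9) + o(1) < 1.9. Second, |2u−v|² = 1 + 2|u−v|² + o(1), so

dist(Λᵢ, Qᵢ) ≥ √17/3 − 1 − o(1) > 1/3.

Since p is at distance ≈ 2 from Λᵢ, the set Λᵢ is a tip.

Any other tip R lies in Qᵢ. The point of Cᵢ far from R must then lie in Λᵢ, so dist(R,Λᵢ) ≥ 2−2η. By (F), p is at distance less than 1/3 from R, and hence p ∈ R. So there is at most one such tip. The last assertion follows from p ∈ R, diam R ≤ η and Λ_{i+1} ≈ p+2v. ∎

### 5.3 A profitable piece

Let Γ be the multigraph on the marked vertices whose edges are the edges of H⁺ between them and the chains connecting them. It has O(N) vertices and bounded degree. Draw it using the segments between centers of adjacent disks.

If segments ab′ and a′b meet, then

|a−b| + |a′−b′| ≤ |a−b′| + |a′−b|.

The right side is at most the sum of the four radii, so ab or a′b′ is also an edge of H⁺. If the two segments belong to different edges of Γ, this connecting edge has a marked endpoint.

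Perturb the centers to general position, and shortcut any self-crossings. By the previous paragraph, each edge of Γ now has O(1) crossings. Turning the crossings into vertices gives a planar graph of bounded degree with O(N) vertices.

We use the following consequence of the planar separator theorem [11]. For every δ > 0, one can delete at most δm edges from an m-vertex planar graph of bounded degree so that all components have size O_δ(1).

It follows that we can delete at most τN/4 edges of Γ so that every component has at most t₀ vertices, where t₀ is an absolute constant. For each deleted edge of Γ, delete one corresponding edge of H⁺ at a marked endpoint. Call the resulting components of H⁺ *pieces*.

For each deleted edge ab with a ∈ A, give the piece of a an extra copy of the disk b. Now the cells of each piece are covered by that piece's B-disks. The copies cost at most τN/2 in total. By (2), **some piece has B-disks that cost strictly less than its cells.**

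### 5.4 The algorithm finds an improvement

This piece has boundedly many marked vertices and chains. Declare its marked vertices, its extra copies, and the first and last five vertices of each of its chains to be *explicit*. Make at most two more vertices per chain explicit, so that what remains of each chain is empty or has the form

b₀, a₁, b₁, …, a_m, b_m.

Let Y be the explicit cells, and let 𝒟 be the explicit B-disks. For each nonempty remainder, take the two stubs Q₀ and Λ_{m+1} from the adjacent explicit cells. These stubs and 𝒟 cover Y.

Each remainder has one more disk than it has cells, and it contributes two stubs. So (1) is exactly the strict cost inequality for the piece. For a sufficiently large absolute constant t, we have a proposal.

Along each remainder, match the node or stub belonging to Qᵢ with Λ_{i+1}, for i = 0, …, m. When i ≥ 1 and Cᵢ has a nonempty side, make this edge heavy at the node of Qᵢ. These edges exist by Lemma 9, because Qᵢ ∪ Λ_{i+1} ⊂ D(bᵢ). Use the home edges of all other splittable cells outside Y.

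This is a perfect matching. Every cell of a remainder with nonempty side has one light end and one heavy end, so its weight is 0.

The proposal therefore succeeds, contradicting the termination of the algorithm. This proves Theorem 3, and with it Theorem 1. ∎

## References

1. P. K. Agarwal and C. M. Procopiuc. Exact and approximation algorithms for clustering. *Algorithmica* 33, 2002.
2. L. Blank, K. Bringmann, P. Chalermsook, Karthik C. S., B. Kolbe, H. Le and G. van Wordragen. Fine-grained complexity of continuous Euclidean k-center. arXiv:2603.28265, 2026.
3. T. M. Chan and S. Har-Peled. Approximation algorithms for maximum independent set of pseudo-disks. *Discrete Comput. Geom.* 48, 2012.
4. J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *J. Res. Nat. Bur. Standards* 69B, 1965.
5. T. Feder and D. H. Greene. Optimal algorithms for approximate clustering. *STOC*, 1988.
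6. T. F. Gonzalez. Clustering to minimize the maximum intercluster distance. *Theoret. Comput. Sci.* 38, 1985.
7. S. Har-Peled, N. Kumar, D. M. Mount and B. Raichel. Space exploration via proximity search. arXiv:1412.1398, 2014.
8. D. S. Hochbaum and W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. *J. ACM* 32, 1985.
9. D. S. Hochbaum and D. B. Shmoys. A best possible heuristic for the k-center problem. *Math. Oper. Res.* 10, 1985.
10. L. Kozma. The price of incrementality in k-center clustering. arXiv:2606.08713, 2026.
11. R. J. Lipton and R. E. Tarjan. Applications of a planar separator theorem. *SIAM J. Comput.* 9, 1980.
12. N. H. Mustafa and S. Ray. Improved results on geometric hitting set problems. *Discrete Comput. Geom.* 44, 2010.
13. V. Nagarajan, B. Schieber and H. Shachnai. The Euclidean k-supplier problem. *IPCO*, 2013.
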